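\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\io}{\int_\Omega}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[A short proof for a two-species chemotaxis system]
{A short proof of boundedness, blow-up and convergence in a two-species and two-stimuli chemotaxis system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A theorem of Lin and Xiang states that the product of the two cell masses governs boundedness, gradient estimates, exponential convergence and finite time blow-up in a planar chemotaxis system with two species and two signals. We give a shorter proof. One entropy estimate yields boundedness in the fully parabolic case and convergence in all cases, and one Duhamel estimate leads from $L\ln L$ directly to $L^\infty$. The blow-up statement requires finite time blow-up for the fully parabolic Keller--Segel system in a general planar domain. We know no reference for this fact, and we prove it for every mass above $4\pi$.
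\end{abstract}

\maketitle

\section{Introduction and statement of main results}

This paper concerns the chemotaxis system
\begin{equation}\label{sys}
\begin{cases}
u_t=\nabla\cdot(\nabla u-\chi_1u\nabla v)&\text{in }\Omega\times(0,\infty),\\
\tau_1v_t=\Delta v-v+w&\text{in }\Omega\times(0,\infty),\\
w_t=\nabla\cdot(\nabla w-\chi_2w\nabla z-\chi_3w\nabla v)&\text{in }\Omega\times(0,\infty),\\
\tau_2z_t=\Delta z-z+u&\text{in }\Omega\times(0,\infty),\\
\partial_\nu u=\partial_\nu v=\partial_\nu w=\partial_\nu z=0&\text{on }\partial\Omega\times(0,\infty),\\
(u,\tau_1v,w,\tau_2z)=(u_0,\tau_1v_0,w_0,\tau_2z_0)&\text{in }\Omega\times\{0\},
\end{cases}
\end{equation}
where $\Omega\subset\mathbb R^2$ is a smooth bounded domain, $\chi_1,\chi_2>0$, $\chi_3\in\mathbb R$ and $\tau_1,\tau_2\ge0$. It models macrophages $u$ and tumor cells $w$, each attracted by a signal that the other produces \cite{KPE}. The masses $m_1=\io u_0$ and $m_2=\io w_0$ are conserved.

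The one-species counterpart of \eqref{sys} is the minimal Keller--Segel model
\begin{equation}\label{KS}
n_t=\nabla\cdot(\nabla n-n\nabla c),\qquad \tau c_t=\Delta c-c+n,\qquad \partial_\nu n=\partial_\nu c=0.
\end{equation}
Its solutions are bounded if the mass is below $4\pi$, or below $8\pi$ for radial data in a disc \cite{GZ,NSY}. For larger masses, finite time blow-up is known when $\tau=0$ \cite{N95,N01}, and for radial solutions when $\tau>0$ \cite{HV,MW}. For $\tau>0$ without symmetry, Horstmann and Wang \cite{HWa} found solutions that become unbounded in finite or infinite time.

When $\tau_1=\tau_2=0$ and $\chi_3=0$, Tao and Winkler \cite{TW} proved boundedness in \eqref{sys} for two small masses and blow-up for two large ones. The thresholds were sharpened in \cite{YWZ,YXHZ}. When $\tau_1,\tau_2>0$ and $\chi_3=0$, Li and Wang \cite{LW} proved boundedness for two small masses. Lin and Xiang \cite{LX} showed that a small \emph{product} of the masses suffices, allowed $\chi_3\ne0$, and added convergence and blow-up. Their proof uses four energy functionals and a chain of seven successive norm estimates, and it quotes blow-up for \eqref{KS}. We know of no later simplification, and our purpose is to give one.

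To state their theorem, let $C_{GN}$ be a constant such that
\begin{equation}\label{GN}
\|\psi\|_4^4\le 8C_{GN}^4\|\psi\|_2^2\|\nabla\psi\|_2^2+8C_{GN}^4\|\psi\|_2^4,\qquad\psi\in H^1(\Omega),
\end{equation}
where $\|\cdot\|_p$ is the norm of $L^p(\Omega)$. Let $k$ be the best constant in
\begin{equation}\label{k}
\|\varphi-1\|_2^2\le\frac{k}{4|\Omega|}\|\nabla\varphi\|_1^2,\qquad\varphi\in W^{1,1}(\Omega),\quad\bar\varphi=1,
\end{equation}
where a bar denotes the mean over $\Omega$. We abbreviate
\[
P=\frac{k^2m_1m_2\chi_1\chi_2}{|\Omega|^2},\qquad S=\frac{km_2\chi_3}{|\Omega|},\qquad S^\pm=\max\{\pm S,0\}.
\]
Put $\pi^*=8\pi$ if $\Omega$ is a disc and the data are radial, and $\pi^*=4\pi$ otherwise. The initial data are always nonnegative, with
\[
u_0,w_0\in C(\bar\Omega)\setminus\{0\},\qquad \tau_1v_0,\tau_2z_0\in W^{1,\infty}(\Omega),
\]
and $T_m$ denotes the maximal existence time.

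\begin{theorem}[{cf.\ \cite[Theorem 1.1]{LX}}]\label{main}
Problem \eqref{sys} has a unique maximal classical solution. It is positive for $t>0$ and has the following properties.
\begin{enumerate}
\item[(B1)] \textbf{Boundedness.} If
\begin{equation}\label{small}
m_1m_2\chi_1\chi_2<
\begin{cases}
(\pi^*-m_2\chi_3)\pi^*&\text{when }\tau_1=\tau_2=0,\\[1mm]
\dfrac{\sqrt{1-4m_2\chi_3C_{GN}^4}}{4C_{GN}^8}&\text{when }\tau_1,\tau_2>0,
\end{cases}
\end{equation}
then $T_m=\infty$ and
\begin{equation}\label{bdd}
\sup_{0\le t<T_m}\big(\|(u,w)(t)\|_\infty+\|(v,z)(t)\|_{W^{1,\infty}}\big)<\infty.
\end{equation}

\item[(B2)] \textbf{Gradient estimates.} If \eqref{small} holds, or if
\begin{equation}\label{LlnL}
\sup_{0<t<T_m}\big(\|(u\ln u)(t)\|_1+\|(w\ln w)(t)\|_1\big)<\infty,
\end{equation}
then $T_m=\infty$, \eqref{bdd} holds, and for every $j\in\mathbb N$,
\begin{equation}\label{grad}
\sup_{t\ge1}\|(u,v,w,z)(t)\|_{W^{j,\infty}}<\infty.
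\end{equation}

\item[(B3)] \textbf{Exponential convergence.} Suppose that
\begin{equation}\label{ce}
\tau_1=\tau_2=0,\qquad P+S^+<4,
\end{equation}
or that
\begin{equation}\label{cp}
\tau_1,\tau_2>0,\qquad \tfrac{2-\sqrt{22}}3<S<\sqrt2,\qquad P<\tfrac{2\sqrt2}3\min\{1,\tfrac32+S\}.
\end{equation}
Let $\sigma=\mu$ in the first case and $\sigma=\delta$ in the second, where $\mu$ and $\delta$ are the explicit numbers \eqref{mu} and \eqref{delta}. Then $T_m=\infty$ and, for $t\ge1$,
\begin{align*}
\|(u-\bar u_0,w-\bar w_0)(t)\|_{W^{1,\infty}}&\le Ce^{-\sigma t/14},\\
\|(v-\bar w_0,z-\bar u_0)(t)\|_{W^{3,\infty}}&\le Ce^{-\mu t/44}\quad\text{under \eqref{ce}},\\
\|(v-\bar w_0,z-\bar u_0)(t)\|_{W^{2,\infty}}&\le Ce^{-\zeta t/15}\quad\text{under \eqref{cp}},
\end{align*}
where $\zeta=\min\{1/\tau_1,1/\tau_2,\sigma/2\}$.

\item[(B4)] \textbf{Finite time blow-up.} Let $\tau_1=\tau_2$ and $\chi_3=0$. For all masses with $m_1\chi_2=m_2\chi_1$ and $m_1m_2\chi_1\chi_2>(4\pi)^2$, there is a family of initial data with these masses for which $T_m<\infty$ and
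\[
\limsup_{t\nearrow T_m}\big(\|(u\ln u)(t)\|_1+\|(w\ln w)(t)\|_1\big)=\infty.
\]
\end{enumerate}
\end{theorem}

\begin{remark}[Comparison with the statement in \cite{LX}]\
\begin{itemize}
\item[(P1)] One correction is needed. In \cite{LX}, $\pi^*=8\pi$ for every disc, although the underlying inequality of \cite{NSY} is for radial functions. Radial symmetry cannot be dropped: (B4) with $\tau_1=\tau_2=0$ and $4\pi<m_1\chi_2<8\pi$ would then contradict (B1).
\item[(P2)] Estimate \eqref{grad} contains the bounds of \cite{LX}, which involve at most four derivatives. Likewise, (B4) covers their condition $m_1m_2\chi_1\chi_2>(\pi^*)^2$ for either value of $\pi^*$. Lemma \ref{conv} gives (B3) in every $W^{j,\infty}$, with faster rates, under the single weaker condition $P+4S^+<16$.
\item[(P3)] In \cite{LX}, (B4) is reduced to finite time blow-up for \eqref{KS}. The results quoted there do not supply this when $\tau>0$ and $\Omega$ is not a disc, and we know of none that does. Lemmas \ref{green}, \ref{ED} and \ref{BU} fill this gap and serve no other purpose. A reader who grants blow-up for \eqref{KS}, as \cite{LX} does, can skip them.
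\end{itemize}
\end{remark}

The paper is arranged as follows. Section 2 collects local existence, linear estimates and the Trudinger--Moser inequality.

Section 3 proves (B1), (B2) and (B4). Lemma \ref{ell} condenses the Lyapunov argument of \cite{LX}, which follows \cite{NSY}. Lemma \ref{ent} starts from the testing identities that \cite{LX} use for boundedness. We group each species with the signal it produces, which leaves one free parameter and makes their two functionals for convergence unnecessary. Lemma \ref{inf} passes from $L\ln L$ to $L^\infty$ in one step, for all $\tau_1,\tau_2\ge0$. It uses only uniform integrability, a criterion found for the one-species model by Cao \cite{Cao} through an interpolation inequality. Linear Schauder theory then replaces the higher order energy estimates.

For blow-up we follow Winkler's strategy \cite{W13} of bounding the energy by its dissipation. For radial solutions in critical dimensions see \cite{MW}, and the logarithmic estimates of Mao, Liu and Li \cite{MLL}. In place of symmetry we use conformal reflection and a symmetrized virial identity, tools from the parabolic-elliptic theory \cite{N01,SS}, together with a finite length argument of {\L}ojasiewicz type.

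Section 4 deduces (B3) from Lemma \ref{ent}. The use of \eqref{k} comes from \cite{GZ}, and the final interpolation is as in \cite{LX}.

\section{Preliminaries and linear estimates}

Constants $C$ are independent of time and may change from line to line. We write $G=(1-\Delta)^{-1}$ and $e^{t\Delta}$ for the Neumann resolvent and heat semigroup, and
\[
H(\varphi)=\io\varphi\ln\varphi,\qquad I(\varphi)=\io\frac{|\nabla\varphi|^2}{\varphi}.
\]
Since $\varphi\ln\varphi\ge-1/e$, upper bounds for $H(u)$ and $H(w)$ imply \eqref{LlnL}. The first four lemmas are standard, and we quote them.

\begin{lemma}[Local existence; see \cite{BBTW,HWi,LW,TW}]\label{loc}
Problem \eqref{sys} has a unique maximal classical solution that is continuous on $\bar\Omega\times[0,T_m)$ and has $v,z\in C([0,T_m);W^{1,q})$ for all $q<\infty$. It is smooth and positive for $t>0$, and it preserves the masses of $u$ and $w$ and radial symmetry. If \eqref{bdd} holds, then $T_m=\infty$. The corresponding statements hold for \eqref{KS}.
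\end{lemma}

\begin{lemma}[Heat semigroup; see \cite{Mo} and {\cite[Lemma 1.3]{W10}}]\label{heat}
For $t>0$, and for $C^1$ vector fields $F$ with $F\cdot\nu=0$ on $\partial\Omega$,
\begin{gather*}
\|e^{t\Delta}\varphi\|_\infty\le C(1+t^{-1})\|\varphi\|_1,\qquad
\|e^{t\Delta}\nabla\cdot F\|_\infty\le Ct^{-1/2}\|F\|_\infty,\\
\|\nabla e^{t\Delta}\varphi\|_\infty\le C\min\{t^{-1/2}\|\varphi\|_\infty,\ \|\varphi\|_{W^{1,\infty}}\}.
\end{gather*}
\end{lemma}

We shall apply these bounds to the formula
\begin{equation}\label{rep}
v(t)=e^{(t/\tau_1)(\Delta-1)}v_0+\int_0^{t/\tau_1}e^{-s}e^{s\Delta}w(t-\tau_1s)\,ds
\end{equation}
and to its analogue for $z$. The formula also holds for $\tau_1=0$, with the first term omitted and the upper limit $\infty$.

For noninteger $l>0$, let $\mathcal C^l$ be the class of functions on $\bar\Omega\times(0,\infty)$ whose norms in $C^{l,l/2}(\bar\Omega\times[t,t+1])$ are bounded over $t\ge t_0$, for each $t_0>0$.

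\begin{lemma}[H\"older and Schauder estimates \cite{GT,LSU,Li}]\label{sch}
Let $\varphi$ be smooth and bounded on $\bar\Omega\times(0,\infty)$, with $\partial_\nu\varphi=0$.
\begin{enumerate}
\item[(i)] If $\varphi_t=\Delta\varphi-\nabla\cdot F$ with $F$ bounded and $F\cdot\nu=0$, then $\varphi\in\mathcal C^l$ for some $l\in(0,1)$.
\item[(ii)] If $\tau\varphi_t=\Delta\varphi+b\cdot\nabla\varphi+b_0\varphi+f$ with $\tau>0$ and $b,b_0,f\in\mathcal C^l$, then $\varphi\in\mathcal C^{l+2}$.
\end{enumerate}
Moreover, $G$ and $\nabla G$ are bounded on $C^r(\bar\Omega)$ for every real $r\ge0$.
\end{lemma}

\begin{lemma}[Trudinger--Moser inequality \cite{NSY}]\label{TM}
If $0<\gamma<4\pi$, then
\[
\ln\io e^{|\psi|}\le\frac1{2\gamma}\|\nabla\psi\|_2^2+C_\gamma(1+\|\psi\|_1),\qquad\psi\in H^1(\Omega).
\]
For radial $\psi$ in a disc, this holds for $0<\gamma<8\pi$.
\end{lemma}

For the blow-up proof we need to describe $G$ near the boundary. Let $B_\rho=B_\rho(0)\subset\mathbb R^2$ and $B=B_4$. A \emph{chart} $\Phi:B\to\bar\Omega$ is either a similarity onto a disc in $\Omega$, or a \emph{fold}
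\[
\Phi(y)=\Phi_+(y_1,|y_2|).
\]
Here $\Phi_+$ is a bi-Lipschitz conformal map, smooth up to the boundary, from $B\cap\{y_2\ge0\}$ onto a relatively open subset of $\bar\Omega$, and it takes the diameter into $\partial\Omega$. Folds exist at every boundary point, by the Riemann and Kellogg--Warschawski theorems \cite[Chapter 3]{Po} applied to a smooth simply connected piece of $\Omega$.

Fix finitely many charts whose images of $B_1$ cover $\bar\Omega$. In each of them $J=|\det D\Phi|$ is Lipschitz and bounded away from zero. We put
\[
\tilde\varphi=J\,(\varphi\circ\Phi),\qquad N\tilde\varphi(y)=\frac1{2\pi}\int_B\ln\frac1{|y-y'|}\,\tilde\varphi(y')\,dy'.
\]
Thus a fold counts mass twice.

\begin{lemma}\label{green}
For bounded $\varphi\ge0$ and $x\in\bar\Omega$,
\begin{gather}
\|(G\varphi)\circ\Phi-N\tilde\varphi\|_{C^1(\bar B_2)}\le C\|\varphi\|_1,\label{G1}\\
G\varphi(x)\le\frac1\pi\io\ln^+\frac1{|x-x'|}\,\varphi(x')\,dx'+C\|\varphi\|_1.\label{G2}
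\end{gather}
\end{lemma}

\begin{proof}
Let $R=(G\varphi)\circ\Phi-N\tilde\varphi$. Conformality and the Neumann condition give $\Delta R=J\,(G\varphi)\circ\Phi$ weakly in $B$. Since $G$ maps $L^{3/2}$ into $W^{2,3/2}\subset L^\infty$, duality gives $\|G\varphi\|_3\le C\|\varphi\|_1$. So $R$ and $\Delta R$ are bounded in $L^3(B)$ by $C\|\varphi\|_1$, and the interior $W^{2,3}$ estimate yields \eqref{G1}. Then \eqref{G2} follows, because each chart is Lipschitz and at most two-to-one.
\end{proof}

\section{Boundedness versus blow-up in terms of the product of masses}

\subsection{From $L^1$ to $L\ln L$}
We first show that \eqref{small} implies \eqref{LlnL}.

\begin{lemma}\label{ell}
If $\tau_1=\tau_2=0$ and \eqref{small} holds, then so does \eqref{LlnL}.
\end{lemma}

\begin{proof}
Consider the inner product $\langle\varphi,\psi\rangle=\io\varphi\,G\psi$ and the functional
\[
\mathcal L=\chi_2H(u)+\chi_1H(w)-\chi_1\chi_2\langle u,w\rangle-\tfrac12\chi_1\chi_3\langle w,w\rangle.
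\]
Since $v=Gw$ and $z=Gu$,
\[
\mathcal L'=-\chi_2\io u|\nabla(\ln u-\chi_1v)|^2-\chi_1\io w|\nabla(\ln w-\chi_2z-\chi_3v)|^2\le0.
\]
Choose $0<\gamma_0<\gamma<\pi^*$ with $m_1m_2\chi_1\chi_2\le(\gamma_0-m_2\chi_3)\gamma_0$. By Young's inequality,
\[
\chi_1\chi_2\langle u,w\rangle+\tfrac12\chi_1\chi_3\langle w,w\rangle
\le\frac{\gamma_0\chi_2}{2m_1}\langle u,u\rangle+\frac{\gamma_0\chi_1}{2m_2}\langle w,w\rangle.
\]
Jensen's inequality and Lemma \ref{TM}, applied to $\psi=\gamma Gu/m_1$, give
\[
\frac\gamma{m_1}\langle u,u\rangle-H(u)=\io u\ln\frac{e^\psi}u\le m_1\ln\io\frac{e^\psi}{m_1}\le\frac\gamma{2m_1}\langle u,u\rangle+C.
\]
Thus $\frac{\gamma}{2m_1}\langle u,u\rangle\le H(u)+C$, and likewise for $w$. Hence
\[
\mathcal L(0)\ge\mathcal L\ge(1-\gamma_0/\gamma)\big(\chi_2H(u)+\chi_1H(w)\big)-C.\qedhere
\]
\end{proof}

The next lemma serves for both boundedness and convergence. Put
\begin{gather*}
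U=u/\bar u_0,\qquad Z=z/\bar u_0,\qquad W=w/\bar w_0,\qquad V=v/\bar w_0,\\
\eta_1=\chi_1\bar w_0,\qquad\eta_2=\chi_2\bar u_0,\qquad\eta_3=\chi_3\bar w_0.
\end{gather*}
Then $(U,V,W,Z)$ solves \eqref{sys} with $\eta_i$ in place of $\chi_i$, and $\bar U=\bar W=1$.

\begin{lemma}\label{ent}
Let $\tau_1,\tau_2\ge0$. Suppose that $\kappa_0>0$ and $K\ge0$ satisfy
\begin{equation}\label{PS}
\|\varphi-1\|_2^2\le\kappa_0I(\varphi)+K\qquad\text{for all positive }\varphi\in C^1(\bar\Omega)\text{ with }\bar\varphi=1,
\end{equation}
and that $\kappa>\kappa_0$ and $\theta\in(0,1)$ satisfy
\begin{equation}\label{gain}
(\kappa^2\eta_1\eta_2)^2\le4(1-\theta)(\theta-\kappa\eta_3).
\end{equation}
Then on $(0,T_m)$, with the convention $2/0=\infty$,
\[
H(U)+H(W)\le C(e^{-\lambda t}+K),\qquad\lambda=\min\Big\{\frac1{\kappa_0}-\frac1\kappa,\ \frac2{\tau_1},\ \frac2{\tau_2}\Big\}.
\]
\end{lemma}

\begin{proof}
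Write $f=U-1$, $g=W-1$, $p=-\Delta V$ and $q=-\Delta Z$. The number $b=2\theta-\kappa\eta_3$ is positive by \eqref{gain}. Set
\[
E_1=\kappa H(U)+\frac{\tau_2}2\|\nabla Z\|_2^2,\qquad E_2=\kappa H(W)+\frac{b\tau_1}2\|\nabla V\|_2^2.
\]
Test the equations for $U,V,W,Z$ with $\ln U,p,\ln W,q$, and use Young's inequality:
\begin{align*}
E_1'+\kappa I(U)+\|\nabla Z\|_2^2&=\io(\kappa\eta_1fp+fq-q^2)\\
&\le\|f\|_2^2+\frac{\kappa^2\eta_1^2}2\|p\|_2^2-\frac12\|q\|_2^2,\\
E_2'+\kappa I(W)+b\|\nabla V\|_2^2&=\io(\kappa\eta_2gq+2\theta gp-bp^2)\\
&\le\|g\|_2^2+\frac{\kappa^2\eta_2^2}{4(1-\theta)}\|q\|_2^2-(\theta-\kappa\eta_3)\|p\|_2^2.
\end{align*}
Since $0\le H(U)\le\io U(U-1)=\|f\|_2^2$, assumption \eqref{PS} gives
\[
\kappa I(U)-\|f\|_2^2\ge(\kappa/\kappa_0-1)\|f\|_2^2-CK\ge\lambda\kappa H(U)-CK,
\]
and likewise for $W$. Now let $E=\frac{\kappa^2\eta_2^2}{2(1-\theta)}E_1+E_2$. In the resulting inequality for $E$, the terms in $q$ cancel, and the coefficient of $\|p\|_2^2$ is nonpositive by \eqref{gain}. Hence $E'+\lambda E\le CK$, and the claim follows.
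\end{proof}

Suppose now that $\tau_1,\tau_2>0$. By \eqref{GN} with $\psi=\sqrt\varphi$, inequality \eqref{PS} holds with $\kappa_0=2C_{GN}^4|\Omega|$ and some $K$. Condition \eqref{small} then reads
\[
(\kappa_0^2\eta_1\eta_2)^2<1-2\kappa_0\eta_3.
\]
So \eqref{gain} holds with $\theta=\frac12$ and $\kappa$ slightly larger than $\kappa_0$. Thus \eqref{small} implies \eqref{LlnL} in this case too.

\subsection{From $L\ln L$ to $L^\infty$}

\begin{lemma}\label{inf}
For any $\tau_1,\tau_2\ge0$, \eqref{LlnL} implies \eqref{bdd}, and hence $T_m=\infty$.
\end{lemma}

\begin{proof}
Fix $T<T_m$ and $\eps\in(0,1)$, and let $M=\max_{[0,T]}(\|u\|_\infty+\|w\|_\infty)$. No constant below depends on $T$, and only those marked with $\eps$ depend on $\eps$.

By \eqref{LlnL} there is a level $L_\eps$ with $\|(w-L_\eps)^+\|_1\le\eps^2$ at all times. Splitting $w$ at this level, we obtain from Lemma \ref{heat} that on $[0,T]$,
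\[
\|\nabla e^{s\Delta}w\|_\infty\le Cs^{-1/2}\|e^{s\Delta/2}w\|_\infty\le s^{-1/2}\big(C\min\{M,\eps^2/s\}+C_\eps\big).
\]
The same holds for $u$. As $\int_0^\infty s^{-1/2}\min\{M,\eps^2/s\}\,ds=4\eps\sqrt M$, formula \eqref{rep} yields
\begin{equation}\label{drift}
\|\nabla v\|_\infty+\|\nabla z\|_\infty\le C\eps\sqrt M+C_\eps\qquad\text{on }[0,T].
\end{equation}
For $h>0$ and $t\le T$, apply Duhamel's formula to $u$ and $w$ on $[(t-h)^+,t]$. The linear terms are bounded by the initial data if $t\le h$, and by $C(1+1/h)$ otherwise, since mass is conserved. Thus
\[
M\le C(1+1/h)+C\sqrt h\,M\big(\eps\sqrt M+C_\eps\big).
\]
The choice $h=1/(\eps M)$ gives $M\le C+C\sqrt\eps\,M+C_\eps\sqrt M$. For small $\eps$ this bounds $M$ independently of $T$. Now \eqref{rep} and \eqref{drift} give \eqref{bdd}.
\end{proof}

This proves (B1).

\subsection{Gradient estimates of all orders}

\begin{lemma}\label{smooth}
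If \eqref{bdd} holds, then so does \eqref{grad}.
\end{lemma}

\begin{proof}
By Lemma \ref{sch}(i), $u,w\in\mathcal C^l$ for some $l\in(0,1)$. Whenever $u,w\in\mathcal C^l$, we also have $v,\nabla v,\Delta v\in\mathcal C^l$. For $\tau_1>0$ this follows from Lemma \ref{sch}(ii). For $\tau_1=0$ it holds because $\Delta v=v-w$, and because $G$ and $\nabla G$ are bounded on every $C^r(\bar\Omega)$ and commute with derivatives and differences in time. The same applies to $z$. So the equation
\[
u_t=\Delta u-\chi_1\nabla v\cdot\nabla u-\chi_1(\Delta v)u
\]
and its analogue for $w$ have coefficients in $\mathcal C^l$, whence $u,w\in\mathcal C^{l+2}$. Induction gives \eqref{grad}.
\end{proof}

This proves (B2).

\subsection{Blow-up in finite time}
Let $(n,c)$ solve \eqref{KS} with $\tau\ge0$ and $\io n=m$. Testing the equations with $\ln n-c$ and $c_t$ gives the usual identity $\mathcal F'=-\mathcal D$, where
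\[
\mathcal F=H(n)-\io nc+\frac12\io(|\nabla c|^2+c^2),\qquad
\mathcal D=\io n|\nabla(\ln n-c)|^2+\tau\io c_t^2.
\]
We shall bound $-\mathcal F$ by $\ln(2+\mathcal D)$ under the condition
\begin{equation}\label{two}
\int_{\Omega\cap(B_r(x)\cup B_r(x'))}n\le6\pi\qquad\text{for all }x,x'\in\bar\Omega.
\end{equation}
A virial identity will show that, unless $\mathcal D$ is large, the highest peak has mass close to $8\pi$ in a chart. By \eqref{two} it then sits at the boundary, and the remaining mass is subcritical. Neither part can have very negative energy.

\begin{lemma}\label{ED}
Let $r\in(0,1)$. There is $C_*=C_*(\Omega,\tau,m,r)>0$ such that
\[
-\mathcal F\le C_*\ln(2+\mathcal D)
\]
at every time in $(0,T_m)$ at which \eqref{two} holds.
\end{lemma}

\begin{proof}
Let $\eps\in(0,1)$ be small, depending only on $\Omega,\tau,m,r$. The constants $C$ and $O(1)$ depend only on these four quantities, and not on $\eps$. Put
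\[
\Lambda=\sqrt{2+\mathcal D},\qquad L=4\ln(\Lambda/\eps)>1,\qquad \ell=\tfrac14\max_{\bar\Omega}Gn.
\]
We shall repeatedly use Young's inequality in the form
\begin{equation}\label{Y}
ab\le a\ln a+e^b,\qquad a\ge0,\ b\in\mathbb R.
\end{equation}
The function $h=c-Gn=-\tau Gc_t$ satisfies $\|h\|_{H^2}\le C\Lambda$. By \eqref{Y},
\begin{equation}\label{flux}
|\nabla n-n\nabla Gn|\le n|\nabla(\ln n-c)|+n|\nabla h|\le\Lambda(n\ln^+n+\psi),
\end{equation}
where $\psi=\Lambda^{-1}n|\nabla(\ln n-c)|+e^{|\nabla h|/\Lambda}$. The Cauchy--Schwarz inequality and Lemma \ref{TM} give $\|\psi\|_1\le C$.

Completing the square, we have $\mathcal F=\mathcal E+\frac12\|h\|_{H^1}^2$, where
\[
\mathcal E=H(n)-\frac12\io nGn\ge\io n\ln^+n-2m\ell-C.
\]
There is nothing to prove if $\mathcal E\ge0$ or if $\eps\ell\le L$. So we assume that
\begin{equation}\label{wlog}
1<L<\eps\ell,\qquad\io n\ln^+n\le C\ell.
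\end{equation}
Choose a chart and $y_0\in B_1$ with $Gn(\Phi(y_0))=4\ell$. If the chart is a fold, take $y_0$ in the closed upper half-plane. For $y\in B$ and $\alpha\ge0$, define
\[
s(y)=\ln^+\frac1{|y-y_0|},\qquad M(\alpha)=\int_{\{s>\alpha\}}\tilde n,\qquad
Q=\int_0^\infty|M-8\pi\one_{(0,\ell)}|\,d\alpha.
\]
Then $M$ is nonincreasing, $M\le2m$, and \eqref{G1} gives
\begin{equation}\label{total}
\int_0^\infty M\,d\alpha=\int_Bs\,\tilde n=8\pi\ell+O(1).
\end{equation}

\emph{Step 1: the virial estimate.} We claim that
\begin{equation}\label{Q1}
Q\le C(L+\eps Y),\qquad\text{where }Y=\int_Be^{-s/4}\,(n\ln^+n)\circ\Phi.
\end{equation}
Define $\omega$ by $\omega(0)=0$ and $\omega'=\one_{(L,\infty)}\operatorname{sgn}(M-8\pi)$, and let
\[
\xi(y)=\omega(s(y))(y-y_0).
\]
This field is supported in $\{s\ge L\}\subset B_2$, where $|\xi|\le se^{-s}\le e^{-s/2}\le\eps\Lambda^{-1}e^{-s/4}$. Also $|\nabla\cdot\xi-2\omega(s)|\le1$. If $d'=|y'-y_0|\le d=|y-y_0|$, then
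\[
|\xi(y)-\xi(y')-\omega(s(y))(y-y')|\le d'\ln(d/d')\le d-d'\le|y-y'|.
\]
Integrating by parts and symmetrizing, we therefore find
\begin{align*}
&\int_B\xi\cdot(\nabla\tilde n-\tilde n\nabla N\tilde n)\\
&\quad=-\int_B\tilde n\,\nabla\cdot\xi+\frac1{4\pi}\iint_{B\times B}\frac{(\xi(y)-\xi(y'))\cdot(y-y')}{|y-y'|^2}\,\tilde n(y)\tilde n(y')\\
&\quad=-2\int_B\omega(s)\tilde n+\frac1{4\pi}\iint_{B\times B}\omega\big(\min\{s(y),s(y')\}\big)\tilde n(y)\tilde n(y')+O(1)\\
&\quad=\int_0^\infty\omega'\Big(\frac{M^2}{4\pi}-2M\Big)d\alpha+O(1)
=\frac1{4\pi}\int_L^\infty M|M-8\pi|\,d\alpha+O(1).
\end{align*}
By \eqref{G1} and the Lipschitz continuity of $J$,
\[
|\nabla\tilde n-\tilde n\nabla N\tilde n|\le C\big(|\nabla n-n\nabla Gn|+n\big)\circ\Phi\qquad\text{a.e. in }B_2.
\]
So \eqref{flux} bounds the first integral of the chain by $C(1+\eps Y)$, and hence
\[
\int_0^\infty M|M-8\pi|\,d\alpha\le C(L+\eps Y).
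\]
Let $\ell'=\inf\{\alpha\ge0:M(\alpha)\le4\pi\}$. Then $4\pi|M-8\pi\one_{(0,\ell')}|\le M|M-8\pi|$ on $(0,\infty)$, which proves \eqref{Q1} with $\ell'$ in place of $\ell$. By \eqref{total} it follows that $|\ell-\ell'|\le C(L+\eps Y)$, and \eqref{Q1} is proved.

\emph{Step 2: the peak lies at the boundary.} By \eqref{wlog} and \eqref{Q1}, $Q\le C\eps\ell<\pi\ell$. Since $M$ is nonincreasing, this forces $M(\ell/2)>6\pi$. The disc $A=\{s>\ell/2\}$ has radius $e^{-\ell/2}\le e^{-1/(2\eps)}$, so $\Phi(A)\subset B_r(\Phi(y_0))$. By \eqref{two}, $\Phi$ cannot be injective on $A$. Hence $\Phi$ is a fold and $A$ meets the diameter. Put
\[
n_1=n\one_{\Phi(A)},\qquad n_2=n-n_1,\qquad X=\io n_2\ln^+n_2.
\]
Then $\io n_1\ge\frac12M(\ell/2)>3\pi$, and \eqref{two} gives
\begin{equation}\label{rest}
\int_{\Omega\cap B_r(x)}n_2\le3\pi\qquad\text{for all }x\in\bar\Omega.
\end{equation}
Both $A$ and its mirror image lie within distance $3e^{-\ell/2}$ of $y_0$. Hence $Y\le CX+C\ell e^{-\ell/8}\le C(X+1)$ by \eqref{wlog}, and
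\begin{equation}\label{Q2}
Q\le C(L+\eps X).
\end{equation}

\emph{Step 3: the energy.} Regard $s$ as a function on $\Omega$ by means of $\Phi_+^{-1}$, with $s=0$ outside the chart. Then $\Phi(A)=\{s>\ell/2\}$. The function $\beta(\alpha)=\min\{\alpha,|\alpha-\ell|\}$ is $1$-Lipschitz and vanishes at $0$ and $\ell$. Therefore
\begin{equation}\label{tight}
\io n_1|s-\ell|+\io n_2s\le\int_B\beta(s)\tilde n=\int_0^\infty\beta'\,(M-8\pi\one_{(0,\ell)})\,d\alpha\le Q.
\end{equation}
We estimate the three terms of
\[
\mathcal E=\int_{\Phi(A)}n\Big(\ln n-\frac12Gn\Big)-\frac12\io n_2Gn_1+\Big(H(n_2)-\frac12\io n_2Gn_2\Big).
\]

For the first, use $\frac12Gn\le2\ell$ and \eqref{Y} with $b=2\ell-3|s-\ell|\le2s-|s-\ell|$. In polar coordinates, $\int_{\Phi(A)}e^b\le C\int_0^\infty e^{-|\alpha-\ell|}d\alpha\le C$. By \eqref{tight}, the first term is at least $-3Q-C$.

For the second, we have $Gn_1\le C(1+s)$. Indeed, $Gn_1\le4\ell\le8(1+s)$ where $s\ge\ell/2-1$. Every other point has distance at least $e^{-s}/C$ from $\Phi(A)$, so there the bound follows from \eqref{G2}. By \eqref{tight}, the second term is at least $-CQ-C$.

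For the third, use \eqref{G2}, then \eqref{Y} with $b=\frac53\ln\frac1{|x-x'|}$, and then \eqref{rest}:
\begin{align*}
\frac12\io n_2Gn_2&\le\frac3{10\pi}\iint_{|x-x'|<r}\big((n_2\ln^+n_2)(x)+|x-x'|^{-5/3}\big)n_2(x')+C\\
&\le\frac9{10}X+C.
\end{align*}
So the third term is at least $\frac1{10}X-C$.

Together with \eqref{Q2}, these bounds give $\mathcal E\ge(\frac1{10}-C\eps)X-CL\ge-CL$. Since $\eps$ is now fixed, the lemma follows.
\end{proof}

\begin{lemma}\label{BU}
For every $\tau\ge0$ and $m>4\pi$, there is a family of smooth nonnegative data of mass $m$ for which the solution of \eqref{KS} has $T_m<\infty$.
\end{lemma}

\begin{proof}
Fix a fold $\Phi$. For small $\eps>0$, let $\varphi_\eps\le C\eps^{-2}$ be a smooth probability density on $\Omega$ supported in $\Phi(B_\eps)$. By \eqref{G1}, $G\varphi_\eps\ge\frac1\pi\ln\frac1\eps-C$ on $\Phi(B_\eps)$. With $m_0=\min\{m,5\pi\}$, take
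\[
n_0=m_0\varphi_\eps+\frac{m-m_0}{|\Omega|},\qquad c_0=Gn_0.
\]
The function $f=-\mathcal F$ is nondecreasing. Since $m_0>4\pi$,
\[
f(0)=\frac12\io n_0Gn_0-H(n_0)\ge\Big(\frac{m_0^2}{2\pi}-2m_0\Big)\ln\frac1\eps-C\to\infty\qquad\text{as }\eps\to0.
\]

Fix $r\in(0,1)$ with $8\pi r^2m\le|\Omega|$. Given two discs of radius $r$, let $0\le\psi\le1$ equal $1$ on them, vanish outside the concentric discs of radius $2r$, and satisfy $|\nabla\psi|\le1/r$. Then
\[
\io n_0\psi\le5\pi+1,\qquad\Big|\frac d{dt}\io n\psi\Big|=\Big|\io n\nabla(\ln n-c)\cdot\nabla\psi\Big|\le\frac{\sqrt{m\mathcal D}}r.
\]
So \eqref{two} holds on the largest interval $(0,T)\subset(0,T_m)$ on which $\int_0^t\sqrt{\mathcal D}\le r/\sqrt m$. If $\eps$ is small, Lemma \ref{ED} gives $f'=\mathcal D\ge e^{f/C_*}-2\ge f^4$ on this interval. Hence
\[
Tf(0)^2\le\int_0^T\sqrt{\mathcal D}\,dt\le\int_0^T\frac{f'}{f^2}\,dt\le\frac1{f(0)}<\frac r{\sqrt m}.
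\]
The strict inequality forces $T=T_m$, and so $T_m\le f(0)^{-3}$.
\end{proof}

\begin{proof}[Proof of (B4)]
We use the reduction of \cite{LX}. Let $\tau=\tau_1=\tau_2$ and $m=m_1\chi_2=m_2\chi_1>4\pi$, and take $(n,c)$ from Lemma \ref{BU}. Then
\[
(u,v,w,z)=(n/\chi_2,\ c/\chi_1,\ n/\chi_1,\ c/\chi_2)
\]
solves \eqref{sys} with masses $m_1,m_2$ and has the same finite maximal time. By Lemma \ref{inf}, \eqref{LlnL} fails.
\end{proof}

\section{Exponential convergence when the product of masses is small}

\begin{lemma}\label{conv}
Let $\tau_1,\tau_2\ge0$, and let $\rho$ be the positive root of $\rho^2=S^+\rho+P$. Suppose that $\rho<4$, that is, $P+4S^+<16$, and put
\[
\lambda=\min\Big\{\frac{4-\rho}k,\ \frac2{\tau_1},\ \frac2{\tau_2}\Big\}.
\]
Then $T_m=\infty$, and for all $j\in\mathbb N$ and $\lambda'<\lambda/2$ there is $C$ such that
\[
\|(u-\bar u_0,\ v-\bar w_0,\ w-\bar w_0,\ z-\bar u_0)(t)\|_{W^{j,\infty}}\le Ce^{-\lambda't},\qquad t\ge1.
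\]
\end{lemma}

\begin{proof}
Since $\|\nabla\varphi\|_1^2\le|\Omega|I(\varphi)$ when $\bar\varphi=1$, \eqref{k} gives \eqref{PS} with $\kappa_0=k/4$ and $K=0$. Take $\kappa=k/\rho$ and $\theta=\frac12(1+\kappa\eta_3^+)$. As $P=k^2\eta_1\eta_2$ and $S=k\eta_3$, the equation for $\rho$ says that $\kappa^2\eta_1\eta_2=1-\kappa\eta_3^+$. So $\theta<1$ and
\[
4(1-\theta)(\theta-\kappa\eta_3)\ge(1-\kappa\eta_3^+)^2=(\kappa^2\eta_1\eta_2)^2.
\]
Lemma \ref{ent} now gives $H(U)+H(W)\le Ce^{-\lambda t}$. In particular, (B2) applies.

The Csisz\'ar--Kullback--Pinsker inequality $\|U-1\|_1^2\le2|\Omega|H(U)$ shows that
\[
\|u-\bar u_0\|_1+\|w-\bar w_0\|_1\le Ce^{-\lambda t/2}.
\]
Formula \eqref{rep} remains true when $\bar w_0$ is subtracted from $v$, $v_0$ and $w$. Since $\lambda\tau_1\le2$, it gives $\|v-\bar w_0\|_1\le C(1+t)e^{-\lambda t/2}$, and likewise for $z-\bar u_0$. The claim follows from \eqref{grad} and the Gagliardo--Nirenberg inequality
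\[
\|\varphi\|_{W^{j,\infty}}\le C\|\varphi\|_{W^{i,\infty}}^{\frac{j+2}{i+2}}\|\varphi\|_1^{\frac{i-j}{i+2}}
\]
with $i$ large.
\end{proof}

It remains to compare $\lambda$ with the rates of \cite{LX}. In our notation these are
\begin{equation}\label{mu}
\mu=\frac{4-P-S^+}{2k^2}\min\Big\{k,\ \frac4{P+2(4-P-S^+)}\Big\}
\end{equation}
and, with $a=\frac12\max\{S^2/2,\,P/\sqrt2\}+\frac12-\frac13S^-$,
\begin{equation}\label{delta}
\begin{split}
\delta=\min\Big\{&\frac{2a-S^2}{2ka},\ \frac{3+2S-3a}{\tau_1(3+S-a)},\ \frac{a^2+(2-3a)P^2}{\tau_2(a^2+(2-a)P^2)},\\
&\frac{2a^2-P^2}{ka^2},\ \frac{2(3+S-2a)}{\tau_1a},\ \frac{2a^2+4(1-a)P^2}{\tau_2aP^2}\Big\}.
\end{split}
\end{equation}
The weight called $\alpha$ in \cite{LX} equals $a/(k\eta_1)^2$.

\begin{proof}[Proof of (B3)]
Since $\rho=S^++P/\rho$, we have $\rho\le\max\{1,P+S^+\}$. Under \eqref{ce} this gives $\rho<4$ and
\[
\lambda\ge\frac{\min\{3,\,4-P-S^+\}}k\ge\frac{4-P-S^+}{2k}\ge\mu.
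\]
Under \eqref{cp} we have $P+S^+<3$, so $\lambda\ge\min\{1/k,2/\tau_1,2/\tau_2\}$. Moreover $S>-1$ and $0<a<1$, so the first three entries of \eqref{delta} are at most $1/k$, $2/\tau_1$ and $1/\tau_2$. Hence $\lambda\ge\delta$.

In both cases $\sigma\le\lambda$. Every rate in (B3) is therefore smaller than $\lambda/2$, and Lemma \ref{conv} completes the proof of Theorem \ref{main}.
\end{proof}

\end{document}
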